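\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^1}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\curv}{\mathfrak{K}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of the number of critical points]{On the growth of the number of critical points of Dirichlet eigenfunctions in planar domains}
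\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau asked whether the number of critical points of the eigenfunctions of the Laplacian grows with the eigenvalue. On Riemannian surfaces the answer is negative, by an example of Jakobson and Nadirashvili. We prove that it is positive in {\em every} smooth bounded planar domain: the number of local extrema of a Dirichlet eigenfunction tends to infinity with the eigenvalue, along the {\em whole} spectrum. The proof combines a degree argument, based on the vector field used by De Regibus and Grossi for the second eigenfunction, with a Liouville theorem for the Helmholtz equation. In strictly star-shaped domains we also obtain a quantitative lower bound.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Om\subset\R^2$ be a bounded domain with $C^\infty$ boundary and let $u\not\equiv0$ be a real solution of
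\begin{equation}
\label{PB}
\begin{cases}
-\Delta u=\la u&\text{in }\Om\\
u=0&\text{on }\partial\Om.
\end{cases}
\end{equation}
We are concerned with the number of critical points of $u$ when $\la$ is large.

Let us first review what happens at the bottom of the spectrum. In a convex domain the first eigenfunction has a single critical point. This goes back to~\cite{bl,app} and was extended to semi-stable solutions of semilinear problems in~\cite{cc,dgm}. De Regibus and Grossi~\cite{dg} proved that the second eigenfunction of a convex domain with large eccentricity has exactly two critical points. For general domains and surfaces no upper bound in terms of the index of the eigenvalue can be expected, see~\cite{bls,ki,zh}.

Lower bounds at high frequency are the subject of a question of Yau (\cite[Problem 76]{ya}, see also the discussion in~\cite{jn}):
\vskip0.2cm
(Y)\,\,{\em Does the number of critical points of an eigenfunction grow to infinity with the eigenvalue?}
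\vskip0.2cm
Jakobson and Nadirashvili~\cite{jn} found a (non flat) metric on the two-dimensional torus with a sequence of eigenfunctions having a bounded number of critical points. So a positive answer must depend on the geometry.

Since every nodal domain contains an extremum, one way to obtain positive results is to count nodal domains. Their number is known to diverge, along suitable sequences of eigenfunctions, under arithmetic or ergodicity assumptions, see for instance~\cite{grs,jz}. This approach cannot apply to all eigenfunctions: on the square and on the round sphere there are eigenfunctions with arbitrarily large eigenvalue and only two nodal domains (Stern, see~\cite{bh}, and Lewy~\cite{le}). As far as we know, (Y) was open for planar domains, even for convex ones and even along a subsequence of eigenfunctions.

We answer it for all smooth planar domains. In fact we only need to count local extrema. Set
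\[
\cN(u):=\sharp\{x\in\Om:\ |u|\text{ has a local maximum at }x\}\in\{1,2,\dots,+\infty\}.
\]

\begin{thm}
\label{thm1}
Let $\Om\subset\R^2$ be a bounded domain with $C^\infty$ boundary. For every $M>0$ there is $\Lambda=\Lambda(\Om,M)$ such that every eigenfunction of~\eqref{PB} with $\la>\Lambda$ satisfies $\cN(u)>M$. In particular, the number of critical points tends to infinity along any sequence of eigenfunctions with $\la\to+\infty$.
\end{thm}

No assumption is made on the topology of $\Om$, on its billiard flow or on the multiplicity of the eigenvalues.

Our second result gives a rate. We say that $\Om$ is {\em strictly star-shaped} if, for some choice of the origin, $x\cdot\nu>0$ on $\partial\Om$, where $\nu$ is the exterior unit normal. Every smooth convex domain has this property.

\begin{thm}
\label{thm2}
If in addition $\Om$ is strictly star-shaped, there is $c=c(\Om)>0$ such that every eigenfunction of~\eqref{PB} satisfies
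\[
\cN(u)\ge c\,\min\left\{\sqrt\la,\ \la\,\frac{\norm{u}_{L^2(\Om)}^4}{\norm{u}_{L^\infty(\Om)}^4}\right\}.
\]
\end{thm}

Recall that $\norm{u}_{L^\infty}\le C\la^{1/4}\norm{u}_{L^2}$ always holds~\cite{gr}. Thus any improvement of this bound by a power of $\la$ gives polynomial growth of $\cN(u)$, and $\cN(u)\ge c\sqrt\la$ as soon as $\norm{u}_{L^\infty}\le C\la^{1/8}\norm{u}_{L^2}$. One cannot hope for more than $\sqrt\la$ for all eigenfunctions: in the unit disk, $J_1(\sqrt\la\,r)\cos t$ has $\cN(u)\sim\frac2\pi\sqrt\la$. We do not know whether $\cN(u)\ge c\sqrt\la$ holds without any condition on $\norm{u}_{L^\infty}$.

The proof of Theorem~\ref{thm1} has two parts, modeled on the two parts of~\cite{dg}. The first one is topological and uses the vector field
\begin{equation}
\label{T}
T:=(u_{yy}u_x-u_{xy}u_y,\ u_{xx}u_y-u_{xy}u_x).
\end{equation}
In~\cite{dgm,dg} the degree of $T$ bounds the number of critical points from above. We use $T$ in the opposite direction. After scaling to $\la=1$ we have $T=-\nabla P$, where $P=\frac12(|\nabla u|^2+u^2)$ is a classical $P$-function (see~\cite{sp}). The flux of $T/|\nabla u|^2$ through the boundary of $\{P>s\}$ is $2\pi$ times the degree of $\nabla u$ in this set, and this degree is at most $\cN(u)$. So a bound on $\cN(u)$ controls both the Dirichlet energy of $P$ and the size of its superlevel sets.

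The second part is a limit on compact sets followed by a Liouville theorem. If $\cN(u)$ stays bounded as $\la\to+\infty$, the energy bound forces every local limit of the rescaled eigenfunctions to be a plane wave. Then $P$ is almost constant on larger and larger disks, against the bound on the superlevel sets.

The paper is organized as follows. Section~\ref{sez2} contains the notation and some elementary facts. The degree argument is in Section~\ref{sez3}. In Section~\ref{sez4} we classify the local limits and prove Theorem~\ref{thm1}, and in Section~\ref{sez5} we prove Theorem~\ref{thm2}.

\section{Preliminary results}
\label{sez2}

Given an eigenfunction, set $R:=\sqrt\la$ and $\Om_R:=R\,\Om$. We replace $u$ by a constant multiple of $u(\cdot/R)$, which does not change $\cN(u)$, so that
\begin{equation}
\label{norm}
-\Delta u=u\ \text{ in }\Om_R,\qquad u=0\ \text{ on }\partial\Om_R,\qquad\max_{\overline\Om_R}P=1,
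\end{equation}
where
\[
q:=|\nabla u|,\qquad P=P[u]:=\tfrac12(q^2+u^2).
\]
Since $R$ is bounded below by a positive constant, the domains $\Om_R$ are uniformly smooth, and the Schauder estimates give
\begin{equation}
\label{schauder}
\norm{u}_{C^3(\overline\Om_R)}\le C(\Om)\norm{u}_{L^\infty(\Om_R)}\le\sqrt2\,C(\Om).
\end{equation}

We write $x=(x_1,x_2)$, $u_i=\partial_{x_i}u$, $a\times b=a_1b_2-a_2b_1$ and $e_t=(\cos t,\sin t)$. Arclength is denoted by $\sigma$ and the curvature of $\partial\Om_R$ by $\curv$. Boundaries of planar sets carry their positive orientation. We set
\begin{equation}
\label{n}
n:=\cN(u)+\frac1{2\pi}\int_{\partial\Om_R}|\curv|\,d\sigma.
\end{equation}
The last term depends only on $\Om$.

Where $q\ne0$ we write $\nabla u=q\,e_\theta$. The angle $\theta$ is defined modulo $2\pi$, and $d\theta$ is a closed $1$-form. For $s\in\R$ we also consider the $\R^2$-valued $1$-form
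\[
\omega=(\omega_1,\omega_2),\qquad\omega_i:=(P-s)\,dx_i-u_i\,du.
\]
The fact that $\omega$ is closed is the conservation of the stress tensor, which underlies the Rellich--Pohozaev identities.

\begin{lemma}
\label{identities}
Let $-\Delta u=u$ in an open set of $\R^2$. Then
\begin{enumerate}[(i)]
\item $T=-\nabla P$;
\item $q^2d\theta=T_1dx_2-T_2dx_1$ where $q\ne0$; in particular, along a boundary with exterior normal $\nu$ we have $q^2d\theta=-\partial_\nu P\,d\sigma$;
\item $q^2\Delta P=\nabla q^2\cdot\nabla P$;
\item $d\omega=0$ and $\omega_1\wedge\omega_2=(P-s)(P-s-q^2)\,dx_1\wedge dx_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{T}, $T=\Delta u\,\nabla u-D^2u\,\nabla u=-u\nabla u-D^2u\,\nabla u$, which is (i). Expanding $q^2d\theta=u_1du_2-u_2du_1$ gives (ii). As $d\theta$ is closed, $\dive(\nabla P/q^2)=0$ where $q\ne0$, and (iii) follows by continuity. Finally
\[
d\omega_1=dP\wedge dx_1-du_1\wedge du=(-\partial_{x_2}P-T_2)\,dx_1\wedge dx_2=0,
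\]
and similarly $d\omega_2=0$. The matrix $(P-s)I-\nabla u\otimes\nabla u$ has eigenvalues $P-s$ and $P-s-q^2$, which gives the formula for $\omega_1\wedge\omega_2$.
\end{proof}

\begin{lemma}
\label{index}
Let $u$ satisfy~\eqref{norm} and $\cN(u)<+\infty$. Every critical point $p$ with $u(p)\ne0$ is isolated, and the index of $\nabla u$ at $p$ is at most $1$. If the index is $1$, then $|u|$ has a local maximum at $p$.
\end{lemma}

\begin{proof}
Assume $u(p)>0$. Since $\Delta u(p)<0$, the Hessian has a negative eigenvalue. By the splitting lemma there are analytic coordinates $(z_1,z_2)$ centered at $p$ in which $u=u(p)+g(z_1)-z_2^2$, with $g$ analytic and $g(0)=g'(0)=0$. If $g\equiv0$ we get a curve of local maxima, which is excluded. So $p$ is isolated. Its index is $1$ if $g$ has a strict local maximum at $0$, and it is $0$ or $-1$ otherwise.
\end{proof}

We will also need some standard facts on entire solutions of the Helmholtz equation. For a distribution $a$ on $\Sph=\R/2\pi\Z$ set
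\[
Ea(x):=\big\langle a(t),e^{ix\cdot e_t}\big\rangle.
\]

\begin{lemma}
\label{herglotz}
Every bounded real solution of $-\Delta v=v$ in $\R^2$ has the form $v=Ea$, with $a(t+\pi)=\overline{a(t)}$. Moreover:
\begin{enumerate}[(i)]
\item if $a\in L^2(\Sph)$, then $\int_{B_r}P[v]\le Cr$ for all $r>0$;
\item if $a\in H^{3/4}(\Sph)$, then $a$ is continuous and, uniformly in $t$,
\begin{equation}
\label{farfield}
\sqrt r\,v(re_t)=2\sqrt{2\pi}\,\mathrm{Re}\big(a(t)e^{i(r-\pi/4)}\big)+o(1)\qquad\text{as }r\to+\infty.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform of $v$ is annihilated by $1-|\xi|^2$, so it is a single layer on the unit circle. The symmetry of $a$ says that $v$ is real. Statement (i) is the trace estimate of Agmon and H\"ormander~\cite{ah}, applied to $v$ and $\nabla v$.

If $a$ is a trigonometric polynomial, \eqref{farfield} is the stationary phase formula. Since $H^{3/4}(\Sph)$ embeds in $C(\Sph)$, by density it is enough to check that $\sqrt r\,|Ea(re_t)|\le C\norm{a}_{H^{3/4}}$ for $r\ge1$. If $a=\sum_ka_ke^{ikt}$, then $Ea(re_t)=2\pi\sum_ki^ka_kJ_k(r)e^{ikt}$. We have $\sum_kJ_k(r)^2=1$ and, by van der Corput's lemma, $J_k(r)^2\le C/r$ for $|k|\le r/2$. Hence $\sum_k(1+|k|)^{-3/2}J_k(r)^2\le C/r$, and the Cauchy--Schwarz inequality concludes.
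\end{proof}

\section{The topological argument}
\label{sez3}

In this section $u$ satisfies~\eqref{norm} and $\cN(u)<+\infty$. For $s>0$ set
\[
U_s:=\{x\in\Om_R:P>s\},\qquad\gamma_s:=\{x\in\Om_R:P=s\},\qquad b(s):=\int_{\partial\Om_R}(P-s)^+d\sigma.
\]
We call $s\in(0,1)$ {\em regular} if it is a regular value of $P$ and of $P|_{\partial\Om_R}$. By Sard's theorem almost every $s$ is regular. In this case $\partial U_s$ is a finite disjoint union of piecewise smooth closed curves, made of arcs of $\gamma_s$ and arcs of $\partial\Om_R$. Note that $q\ne0$ on $\partial U_s$. Indeed $T=-\nabla P\ne0$ on $\gamma_s$, while $q^2=2P>0$ on the arcs of $\partial\Om_R$.

\begin{prop}
\label{degree}
For every regular $s$, the form $d\theta$ is positive along $\gamma_s\subset\partial U_s$ and
\begin{equation}
\label{flux}
\int_{\gamma_s}d\theta=\int_{\gamma_s}\frac{|T|}{q^2}\,d\sigma\le2\pi n.
\end{equation}
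Moreover
\begin{equation}
\label{energy}
\int_{\{P<\tau\}}|\nabla P|^2\le2\pi n\,\tau^2\qquad\text{for every }\tau>0.
\end{equation}
\end{prop}

\begin{proof}
On $\gamma_s$ the exterior normal of $U_s$ is $T/|T|$, so Lemma~\ref{identities} gives $d\theta=|T|q^{-2}d\sigma$. On the rest of $\partial U_s$ the gradient of $u$ is a nonzero multiple of the normal to $\partial\Om_R$, so $d\theta=\curv\,d\sigma$.

The critical points of $u$ in $\overline U_s$ satisfy $u^2\ge2s$. By Lemma~\ref{index} they are finitely many and the sum of their indices is at most $\cN(u)$. Hence
\[
\int_{\gamma_s}d\theta+\int_{\partial U_s\cap\partial\Om_R}\curv\,d\sigma=2\pi\deg(\nabla u,U_s,0)\le2\pi\cN(u),
\]
which proves~\eqref{flux}. Since $q^2\le2s$ on $\gamma_s$, we obtain $\int_{\gamma_s}|\nabla P|\,d\sigma\le4\pi ns$, and~\eqref{energy} follows from the coarea formula.
\end{proof}

The next proposition turns~\eqref{flux} into a bound on the size of $U_s$.

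\begin{prop}
\label{area}
Let $s$ be regular and let $U$ be a union of components of $U_s$.
\begin{enumerate}[(i)]
\item If $\omega$ has a primitive in $\overline U$, then
\[
s\int_U(P-s)\le\big(\pi^2ns+b(s)\big)^2+3\pi n.
\]
\item If $U$ is connected and $\overline U\subset\Om_R$, then, for a constant $C(n)$ depending only on an upper bound for $n$,
\[
s\int_U(P-s)\le C(n)\,(1+\diam U).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step $1$: reduction to $\int_U\omega_1\wedge\omega_2$.}
At each point of $\partial U$ either $P=s$ or $u=0$. Using $q^2-u^2=\dive(u\nabla u)$ and $u\nabla u=\nabla P-\frac12\nabla q^2$ we get
\[
\int_U(P-s)(q^2-u^2)=-\int_Uu\nabla u\cdot\nabla P=-\int_U|\nabla P|^2+\frac12\int_U\nabla q^2\cdot\nabla P.
\]
By (iii) and (ii) of Lemma~\ref{identities},
\[
2\int_U\nabla q^2\cdot\nabla P=\int_U\dive(q^2\nabla P)=-\int_{\partial U}q^4\,d\theta.
\]
Since $q^2-P+s=s+\frac12(q^2-u^2)$, part (iv) of the same lemma gives
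\[
s\int_U(P-s)=-\int_U\omega_1\wedge\omega_2+\frac12\int_U|\nabla P|^2+\frac18\int_{\partial U}q^4\,d\theta.
\]
Recall that $P\le1$ and $q^4\le4$. By~\eqref{energy} the second term on the right is at most $\pi n$. In the third term, the arcs of $\gamma_s$ contribute at most $\pi n$ by~\eqref{flux}, and the arcs of $\partial\Om_R$ contribute at most $\pi n$ by~\eqref{n}. Therefore
\begin{equation}
\label{step1}
s\int_U(P-s)\le\left|\int_U\omega_1\wedge\omega_2\right|+3\pi n.
\end{equation}

\emph{Step $2$: the form $\omega$ along $\partial U$.}
On $\partial U$ define the continuous function
\[
A:=\int_0^u\sqrt{2s-z^2}\,dz.
\]
Then $|A|\le\pi s/2$, and $A=0$ on $\partial\Om_R$. Along $\gamma_s$ we have $dA=q\,du$, hence $\omega=-e_\theta\,dA$. Along $\partial\Om_R$ we have $\omega=(P-s)\,dx$. So along $\partial U$
\begin{equation}
\label{beta}
\omega=\beta-d(Ae_\theta),\qquad\beta:=
\begin{cases}
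A\,de_\theta&\text{on }\gamma_s\\
(P-s)\,dx&\text{on }\partial\Om_R,
\end{cases}
\end{equation}
and by~\eqref{flux}
\begin{equation}
\label{ell}
\int_{\partial U}|\beta|\le\ell:=\pi^2ns+b(s).
\end{equation}
Note also that $\omega\times Ae_\theta=0$ along $\partial U$. Hence, if $\Xi$ is a primitive of $\omega$ along an arc of $\partial U$, on that arc
\begin{equation}
\label{parts}
\Xi\times\omega=\Xi\times\beta-d(\Xi\times Ae_\theta).
\end{equation}

\emph{Step $3$: proof of (i).}
Let $d\Xi=\omega$ in $\overline U$. By Stokes' theorem and~\eqref{parts},
\[
2\int_U\omega_1\wedge\omega_2=\int_{\partial U}\Xi\times\omega=\int_{\partial U}\Xi\times\beta.
\]
On each closed curve of $\partial U$ the integral of $\beta$ equals that of $\omega$, which is zero. So on each curve we may subtract a constant from $\Xi$. By~\eqref{beta} the oscillation of $\Xi$ on such a curve is at most $\ell+\pi s\le2\ell$. Thus $|\int_U\omega_1\wedge\omega_2|\le\ell^2$, and (i) follows from~\eqref{step1}.

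\emph{Step $4$: proof of (ii).}
Now $\partial U\subset\gamma_s$, so $\int_{\partial U}|\beta|\le\pi^2n$. Each closed curve of $\partial U$ contributes a positive multiple of $2\pi$ to~\eqref{flux}, so there are at most $n$ such curves.

From a rightmost point of each inner curve draw the horizontal segment to the right, until it first meets $\partial U$ again. It ends on a curve which extends further to the right. Therefore these segments link all the curves into a tree, and cutting $U$ along them leaves a simply connected domain $U'$. Let $\Xi$ be a primitive of $\omega$ in $U'$, vanishing at some point of $\partial U'$.

The jump of $\Xi$ across a cut is a constant vector. It is, up to sign, a sum of periods of $\omega$ along curves of $\partial U$, so by~\eqref{beta} its norm is at most $\pi^2n$. The cuts have length at most $\diam U$, and $|\omega|\le2$. Together with~\eqref{beta}, this gives $|\Xi|\le C(n)(1+\diam U)$ on $\partial U'$.

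We now estimate $2\int_U\omega_1\wedge\omega_2=\int_{\partial U'}\Xi\times\omega$. The two sides of a cut together contribute at most $2\pi^2n\diam U$. The rest of $\partial U'$ consists of at most $2n$ arcs of $\gamma_s$, and by~\eqref{parts} they contribute at most $C(n)\sup_{\partial U'}|\Xi|$. Then (ii) follows from~\eqref{step1}.
\end{proof}

\section{The asymptotic behavior of the eigenfunctions}
\label{sez4}

We call {\em plane wave} a function of the form $A_0\cos(x\cdot e_t+c)$, where $A_0=0$ is allowed. If $v$ is a plane wave, then $P[v]$ is constant. The goal of this section is the following result.

\begin{prop}
\label{limit}
Let $u^j$ satisfy~\eqref{norm} with $R=R_j\to+\infty$, and assume that $\cN(u^j)$ is bounded. Set $P_j:=P[u^j]$. Then
\[
\max_{\overline\Om_{R_j}}|\nabla P_j|\to0\qquad\text{and}\qquad\max_{\partial\Om_{R_j}}P_j\to0.
\]
\end{prop}

We need a notion of local extremum which survives uniform perturbations. A {\em hill} of a continuous function $v$ on $\R^2$ is a bounded connected component of $\{|v|>c\}$, for some $c>0$. Any bounded open set $D$ with $\max_{\overline D}|v|>\max_{\partial D}|v|$ contains a hill. If $H$ is a hill of $v$ and $w$ is close enough to $v$ in $C(\overline H)$, then $|w|$ has a local maximum in $H$.

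We deduce Proposition~\ref{limit} from two lemmas on entire solutions.

\begin{lemma}
\label{hills}
Let $v=Ea\not\equiv0$ be real, with $a\in H^{3/4}(\Sph)$. Then $v$ has infinitely many pairwise disjoint hills.
\end{lemma}

\begin{proof}
We use~\eqref{farfield} and distinguish two cases.

\emph{Case $1$: $|a|$ is constant.}
Write $a=|a|e^{i\alpha}$ with $\alpha:\R\to\R$ continuous. Since $a(t+\pi)=\overline{a(t)}$, there is an integer $m$ such that $\alpha(t+\pi)=2\pi m-\alpha(t)$ for all $t$. Applying this twice, we see that $\alpha$ is $2\pi$-periodic. Thus, for large integers $k$, the sets
\[
D_k:=\left\{re_t:\ \left|r-\tfrac\pi4+\alpha(t)-k\pi\right|<\tfrac\pi2\right\}
\]
are disjoint bounded annuli. In $D_k$ we have $r=k\pi+O(1)$. By~\eqref{farfield}, $\sqrt{k\pi}\max_{\partial D_k}|v|\to0$, while $\sqrt{k\pi}\max_{\overline D_k}|v|\to2\sqrt{2\pi}\,|a|>0$. So $D_k$ contains a hill for large $k$.

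\emph{Case $2$: $|a|$ is not constant.}
Fix $c$ with $\min|a|<c<\max|a|$. Let $I$ be a component of $\{|a|>c\}$ containing a maximum point of $|a|$. On the arc $\overline I$ we can write $a=|a|e^{i\alpha}$ with $\alpha$ continuous. Define $D_k$ as above, with the restriction $t\in I$. Then
\[
\limsup_{k\to\infty}\sqrt{k\pi}\max_{\partial D_k}|v|\le2\sqrt{2\pi}\,c<2\sqrt{2\pi}\max|a|=\lim_{k\to\infty}\sqrt{k\pi}\max_{\overline D_k}|v|,
\]
and again $D_k$ contains a hill for large $k$.
\end{proof}

\begin{lemma}
\label{liouville}
Let $v$ be a bounded real solution of $-\Delta v=v$ in $\R^2$ and let $P=P[v]$. Assume that, for some $C_0>0$,
\begin{equation}
\label{energy2}
\int_{\{P<\tau\}}|\nabla P|^2\le C_0\tau^2\qquad\text{for every }\tau>0,
\end{equation}
and that $v$ has no infinite family of pairwise disjoint hills. Then $v$ is a plane wave.
\end{lemma}

\begin{proof}
Write $v=Ea$. The support of $a$ is invariant under $t\mapsto t+\pi$. If it is contained in a pair $\{t_0,t_0+\pi\}$, then $v=p_+(x)e^{ix\cdot e_{t_0}}+p_-(x)e^{-ix\cdot e_{t_0}}$ with polynomials $p_\pm$. These are constant because $v$ is bounded, so $v$ is a plane wave. From now on we assume that $\supp a$ is not contained in such a pair, and we look for a contradiction.
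\vskip0.2cm
\emph{Step $1$: if $\mu\ge0$ and $(1+|x|)^\mu\nabla P\in L^2(\R^2)$, then $a\in H^\mu(\Sph)$.}\\
We use the transversality of the circle, as in the classical $L^4$ argument of~\cite{fe}. We have
\[
P(x)=\Big\langle a(t)\otimes a(t'),\ \tfrac12\big(1-\cos(t-t')\big)e^{ix\cdot(e_t+e_{t'})}\Big\rangle.
\]
So $\widehat P$ is a constant multiple of the push-forward of $(1-\cos(t-t'))\,a\otimes a$ under the map $(t,t')\mapsto e_t+e_{t'}$. This map is a two-sheeted covering from $G:=\{\sin(t-t')\ne0\}$ onto $\{0<|\xi|<2\}$. The two sheets are exchanged by $(t,t')\mapsto(t',t)$, which leaves our distribution invariant. Hence in $G$
\[
a\otimes a=g(t,t')\,\widehat P(e_t+e_{t'})
\]
with $g$ smooth. The assumption gives $\xi\widehat P\in H^\mu(\R^2)$, and therefore $a\otimes a\in H^\mu_{loc}(G)$.

Given $t_0$, pick $t_1\in\supp a\setminus\{t_0,t_0+\pi\}$ and a test function $\varphi$, supported close to $t_1$, with $\langle a,\varphi\rangle\ne0$. Testing $a\otimes a$ with $\varphi$ in the second variable shows that $a$ is of class $H^\mu$ near $t_0$. This proves Step $1$.
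\vskip0.2cm
Since $v$ is bounded, so is $P$, and~\eqref{energy2} gives $\nabla P\in L^2(\R^2)$. Thus $a\in L^2(\Sph)$, and by Lemma~\ref{herglotz}
\begin{equation}
\label{AH}
\int_{B_r}P\le Cr\qquad\text{for every }r>0.
\end{equation}

\emph{Step $2$: for $\tau>0$, every bounded component $V$ of $\{P>\tau\}$ contains a hill.}\\
Let $p\in V$ be a maximum point of $P$ in $\overline V$. If $\nabla v(p)\ne0$, then Lemma~\ref{identities}(iii) and the strong maximum principle show that $P$ is constant near $p$. By analyticity $P$ is then constant in $\R^2$, which is impossible because $V$ is bounded. So $\nabla v(p)=0$ and $v(p)^2=2P(p)>2\tau$, whereas $v^2\le2\tau$ on $\partial V$.
\vskip0.2cm
\emph{Step $3$: $P(x)\le C/|x|$.}\\
Otherwise there are points $x_k$ such that, setting $r_k:=|x_k|$ and $\tau_k:=P(x_k)/2$, we have $K_k:=r_k\tau_k\to+\infty$. In particular $r_k\to+\infty$. Let $V_k$ be the component of $\{P>\tau_k\}$ containing $x_k$. If $V_k\subset B_{r_k/2}(x_k)$ for infinitely many $k$, Step $2$ produces infinitely many disjoint hills. So, for large $k$, the set $V_k$ meets every circle $\partial B_\rho(x_k)$ with $\rho\in(r_k/4,r_k/2)$.

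Let $w_k:=\min\{1,(2P/\tau_k-1)^+\}$. By~\eqref{energy2}, $\int_{\R^2}|\nabla w_k|^2\le4C_0$. By~\eqref{AH},
\[
\big|\{w_k>0\}\cap B_{r_k/2}(x_k)\big|\le\frac2{\tau_k}\int_{B_{2r_k}}P\le\frac{Cr_k^2}{K_k}.
\]
Hence there is a set of radii $\rho\in(r_k/4,r_k/2)$, of measure at least $r_k/8$, for which $\{w_k>0\}\cap\partial B_\rho(x_k)$ has length at most $8Cr_k/K_k$. For large $k$ this is less than the length of the circle. So on each of these circles $w_k$ passes from $1$ to $0$ along an arc of length at most $8Cr_k/K_k$, and
\[
\int_{\partial B_\rho(x_k)}|\nabla w_k|^2\,d\sigma\ge\frac{K_k}{8Cr_k}.
\]
Integrating in $\rho$ we get $4C_0\ge K_k/(64C)$, which is false for large $k$.
\vskip0.2cm
\emph{Step $4$: conclusion.}\\
Step $3$ and~\eqref{energy2} give $\int_{\{|x|>r\}}|\nabla P|^2\le Cr^{-2}$ for all $r>0$. Summing over dyadic annuli, we obtain $(1+|x|)^{3/4}\nabla P\in L^2(\R^2)$. By Step $1$, $a\in H^{3/4}(\Sph)$. Then Lemma~\ref{hills} contradicts the assumption on the hills of $v$.
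\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
Let $\cN(u^j)\le N_0$, and let $n_0$ be the corresponding bound for the quantity~\eqref{n}. Take any points $x_j\in\overline\Om_{R_j}$. By~\eqref{schauder}, a subsequence of $u^j(x_j+\cdot)$ converges to a bounded solution $v$ of $-\Delta v=v$, in one of the following ways.
\begin{itemize}
\item The limit is defined in $\R^2$ and the convergence is in $C^2_{loc}$.
\item The limit is defined in a half-plane and vanishes on its boundary. After flattening $\partial\Om_{R_j}$, the convergence is in $C^2_{loc}$ up to the boundary. In this case we extend $v$ to $\R^2$ by odd reflection, so that $P[v]$ is even.
\end{itemize}

On a compact subset of $\{P[v]<\tau\}$ inside the limit domain we have $P_j<\tau$ for large $j$. So~\eqref{energy} passes to the limit, and $v$ satisfies~\eqref{energy2} with $C_0=4\pi n_0$.

Disjoint hills of $v$ in the limit domain give distinct local maxima of $|u^j|$ for large $j$, so there are at most $N_0$ of them. In the case of a half-plane, the closure of a hill does not meet the line of reflection, where $v=0$. In both cases $v$ has at most $2N_0$ disjoint hills in $\R^2$. By Lemma~\ref{liouville}, $v$ is a plane wave.

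In particular $\nabla P_j(x_j)\to0$ along the subsequence. As the points $x_j$ were arbitrary, the first claim follows.

Now take the base points on $\partial\Om_{R_j}$. A plane wave vanishing on a line is a multiple of $\sin d$, where $d$ is the signed distance from the line. So, for every fixed integer $m\ge1$,
\begin{equation}
\label{layer}
u^j\big(y-d\,\nu(y)\big)=-\partial_\nu u^j(y)\sin d+o(1),
\end{equation}
uniformly for $y\in\partial\Om_{R_j}$ and $d\in[0,m\pi]$. Suppose that, along a subsequence, $P_j(y_j)\ge c>0$ for some $y_j\in\partial\Om_{R_j}$. Consider the disjoint open sets
\[
D_i^j:=\{x\in\Om_{R_j}:(i-1)\pi<\dist(x,\partial\Om_{R_j})<i\pi\},\qquad i=1,\dots,m.
\]
By~\eqref{layer}, $u^j=o(1)$ on $\partial D_i^j$. On the other hand $|u^j|\ge\sqrt{2c}-o(1)$ at the point $y_j-(i-\frac12)\pi\,\nu(y_j)\in D_i^j$. So for large $j$ each $D_i^j$ contains a local maximum of $|u^j|$. Taking $m>N_0$ we reach a contradiction.
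\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If the statement fails, there is a sequence $u^j$ as in Proposition~\ref{limit}. The corresponding quantities~\eqref{n} are bounded. Let $\epsilon_j:=\max|\nabla P_j|\to0$, and choose $x_j$ with $P_j(x_j)=1$. For large $j$ we have $P_j<\frac1{10}$ on $\partial\Om_{R_j}$. In particular $\epsilon_j>0$.

Choose regular levels $s_j\in(\frac2{10},\frac3{10})$ and $s_j'\in(\frac5{10},\frac6{10})$. Let $U_j\supset U_j'$ be the components of $\{P_j>s_j\}$ and $\{P_j>s_j'\}$ containing $x_j$. Their closures lie in $\Om_{R_j}$, and $b(s_j')=0$.

We have $P_j\ge\frac7{10}$ in the disk of center $x_j$ and radius $3/(10\epsilon_j)$. This disk cannot reach $\partial\Om_{R_j}$, so it is contained in $U_j'$. Therefore
\[
\int_{U_j'}(P_j-s_j')\to+\infty.
\]
By Proposition~\ref{area}(i), for large $j$ the form $\omega$ associated with $u^j$ and $s_j'$ has no primitive in $\overline{U_j'}$. If $\Om$ is simply connected, this is already a contradiction.

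In general it follows that $\omega$ has a nonzero period along a curve of $\partial U_j'$. Since $\omega$ is closed in $\Om_{R_j}$, this curve surrounds a component of $\partial\Om_{R_j}$. Hence $\diam U_j'\ge cR_j$, with $c=c(\Om)>0$.

In the $1/(10\epsilon_j)$-neighborhood of $U_j'$ we have $P_j\ge\frac4{10}$, so this neighborhood is contained in $U_j$. As $U_j'$ is connected, the area of the neighborhood is at least $cR_j/(10\epsilon_j)$. Thus
\[
\int_{U_j}(P_j-s_j)\ge\frac{cR_j}{100\,\epsilon_j}.
\]
By Proposition~\ref{area}(ii) the left-hand side is $O(R_j)$. This contradicts $\epsilon_j\to0$.
\end{proof}

\section{Star-shaped domains: proof of Theorem~\ref{thm2}}
\label{sez5}

In this section $\Om$ is strictly star-shaped with respect to the origin, $u$ satisfies~\eqref{norm} and $\cN(u)<+\infty$. The constants $c,C,C_1$ are positive and depend only on $\Om$. We have $x\cdot\nu\ge cR$ on $\partial\Om_R$. Set
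\[
M(s):=\int_{\Om_R}(P-s)^+.
\]
Since $\Om_R$ is simply connected, Proposition~\ref{area}(i) applies to $U=U_s$. As $M$ and $b$ are continuous, we get
\begin{equation}
\label{M}
sM(s)\le\big(\pi^2ns+b(s)\big)^2+3\pi n\qquad\text{for every }s\in(0,1].
\end{equation}
The star-shapedness lets us estimate $b(s)$ through a Rellich--Pohozaev identity.

\begin{prop}
\label{boundary}
If $n\le R$, then for every $s\in(0,1]$
\[
b(s)\le C\left(\frac{M(s)}R+s\sqrt{nR}\right).
\]
\end{prop}

\begin{proof}
Let $t$ be a regular level and let $\omega$ be the form associated with $t$. Then $d(x\times\omega)=(u^2-2t)\,dx_1\wedge dx_2$. By~\eqref{beta}, along $\partial U_t$ we have
\[
x\times\omega=x\times\beta+dx\times Ae_\theta-d(x\times Ae_\theta).
\]
So Stokes' theorem gives
\[
\int_{U_t}(u^2-2t)=\int_{\partial\Om_R}(P-t)^+\,x\cdot\nu\,d\sigma+\int_{\gamma_t}A\,(x\times de_\theta+dx\times e_\theta).
\]
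Using $u^2\le2P$, $|A|\le\pi t/2$ and~\eqref{flux}, we find
\begin{equation}
\label{poho}
cR\,b(t)\le2M(t)+Ct\,\big(nR+|\gamma_t|\big),
\end{equation}
where $|\gamma_t|$ is the length of $\gamma_t$.

Let $\delta:=\frac12\sqrt{n/R}$. By the coarea formula, the Cauchy--Schwarz inequality and~\eqref{energy},
\[
\int_{(1-\delta)s}^s|\gamma_t|\,dt\le\int_{\{P<s\}}|\nabla P|\le CRs\sqrt n.
\]
Hence there is a regular $t\in((1-\delta)s,s)$ with $|\gamma_t|\le CR^{3/2}$. For this $t$ we have $b(s)\le b(t)$ and
\[
M(t)\le M(s)+\delta s|\Om_R|\le M(s)+Cs\sqrt n\,R^{3/2}.
\]
Inserting these bounds in~\eqref{poho} and using $1\le n\le R$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Since $\cN(u)\ge1$, we have $n\le C\cN(u)$. So it is enough to bound $n$ from below, and we may assume $n\le R$. Set $m(s):=M(s)/(sR^2)$. By~\eqref{M} and Proposition~\ref{boundary}, there is $C_1\ge1$ such that
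\[
m(s)\le C_1\left(m(s)^2+\frac nR+\frac n{s^2R^2}\right)\qquad\text{for every }s\in(0,1].
\]
If $n\ge R/(16C_1^2)$ we are done, because $R=\sqrt\la$. Otherwise let $s_*:=4C_1\sqrt n/R$. We claim that
\begin{equation}
\label{final}
\int_{\Om_R}P\le Cs_*R^2.
\end{equation}
This is clear if $s_*\ge1$. If $s_*<1$, then for $s\in[s_*,1]$
\[
m(s)\le C_1m(s)^2+\frac1{8C_1},
\]
so $m$ never takes the value $1/(2C_1)$ in this interval. Since $m$ is continuous and $m(1)=0$, we get $m(s_*)<1/(2C_1)$. Now~\eqref{final} follows from $\int_{\Om_R}P\le M(s_*)+s_*|\Om_R|$.

Finally, $\int_{\Om_R}P=\int_{\Om_R}u^2$, and $1=\max P\le C\norm{u}_{L^\infty}^2$ by~\eqref{schauder}. So~\eqref{final} gives
\[
\int_{\Om_R}u^2\le C\sqrt n\,R\,\norm{u}_{L^\infty(\Om_R)}^2.
\]
Scaling back to $\Om$, this reads $\sqrt\la\,\norm{u}_{L^2(\Om)}^2\le C\sqrt n\,\norm{u}_{L^\infty(\Om)}^2$, which concludes the proof.
\end{proof}

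\begin{thebibliography}{99}

\bibitem{app} A.~Acker, L.~E.~Payne, G.~Philippin, \emph{On the convexity of level lines of the fundamental mode in the clamped membrane problem, and the existence of convex solutions in a related free boundary problem}, Z. Angew. Math. Phys. 32 (1981), 683--694.

\bibitem{ah} S.~Agmon, L.~H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976), 1--38.

\bibitem{bh} P.~B\'erard, B.~Helffer, \emph{Dirichlet eigenfunctions of the square membrane: Courant's property, and A.~Stern's and \AA.~Pleijel's analyses}, in: Analysis and Geometry, Springer Proc. Math. Stat. 127, 2015.

\bibitem{bl} H.~J.~Brascamp, E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

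\bibitem{bls} L.~Buhovsky, A.~Logunov, M.~Sodin, \emph{Eigenfunctions with infinitely many isolated critical points}, Int. Math. Res. Not. IMRN (2020), 10100--10113.

\bibitem{cc} X.~Cabr\'e, S.~Chanillo, \emph{Stable solutions of semilinear elliptic problems in convex domains}, Selecta Math. (N.S.) 4 (1998), 1--10.

\bibitem{dg} F.~De Regibus, M.~Grossi, \emph{On the number of critical points of the second eigenfunction of the Laplacian in convex planar domains}, J. Funct. Anal. 283 (2022), 109496.

\bibitem{dgm} F.~De Regibus, M.~Grossi, D.~Mukherjee, \emph{Uniqueness of the critical point for semi-stable solutions in $\R^2$}, Calc. Var. Partial Differential Equations 60 (2021), Paper No. 25.

\bibitem{fe} C.~Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. 124 (1970), 9--36.

\bibitem{grs} A.~Ghosh, A.~Reznikov, P.~Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013), 1515--1568.

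\bibitem{gr} D.~Grieser, \emph{Uniform bounds for eigenfunctions of the Laplacian on manifolds with boundary}, Comm. Partial Differential Equations 27 (2002), 1283--1299.

\bibitem{jn} D.~Jakobson, N.~Nadirashvili, \emph{Eigenfunctions with few critical points}, J. Differential Geom. 53 (1999), 177--182.

\bibitem{jz} J.~Jung, S.~Zelditch, \emph{Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann. 364 (2016), 813--840.

\bibitem{ki} A.~Kislitsyn, \emph{On Courant-like bound for Neumann domain count}, arXiv:2603.26279.

\bibitem{le} H.~Lewy, \emph{On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere}, Comm. Partial Differential Equations 2 (1977), 1233--1244.

\bibitem{sp} R.~Sperb, \emph{Maximum principles and their applications}, Academic Press, New York, 1981.

\bibitem{ya} S.-T.~Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

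\bibitem{zh} H.~Zhang, \emph{Arbitrarily many non-degenerate local maxima of first nonzero eigenfunctions on positively curved two-spheres}, arXiv:2606.26419.

\end{thebibliography}

\end{document}
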